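\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{Approximation of information complexity under a round constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For two-party protocols on finite alphabets, we study how much additional information must be revealed when the number of rounds is limited. By smoothing a Bellman function with a state dependent kernel, we prove that any protocol can be simulated exactly in $r$ rounds at an additional information cost $O(n/r)$, where $n$ is the size of the smaller input alphabet. Hence $O(\sqrt N/\varepsilon)$ rounds suffice to come within $\varepsilon$ of the information complexity of a function whose table has $N$ entries. The previous bound was $(N/\varepsilon)^{O(N)}$. Two examples show that neither the exponent of $n$ nor that of $r$ can be improved in the simulation theorem.
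\end{abstract}

\section*{Introduction}

Following \cite{Kaspi}, Ma and Ishwar \cite{MI11,MI13} studied two terminals that observe correlated sources and exchange messages in order to compute a function of both. The least communication rate achievable with $r$ messages equals the least amount of information that an $r$-round protocol must reveal on a single pair of inputs. When $r$ is left free, one obtains the \emph{information complexity} of the function, which is its amortized communication complexity \cite{BR,Br}. In general no finite number of rounds is optimal. For the AND of two bits, the $r$-round value exceeds the limit by a quantity of order $r^{-2}$, see \cite{BGPW}.

For an arbitrary function, it was not clear at first that the limit could be computed at all. Braverman and Schneider \cite{BS} showed that it can, by proving that $(N/\varepsilon)^{O(N)}$ rounds bring the information cost within $\varepsilon$ of its infimum, $N$ being the number of input pairs. They asked for the true worst-case rate of convergence. Their estimate is the best general one that we know of. It gives a rate $r^{-1/O(N)}$, whose exponent vanishes as the alphabets grow, and it leaves open whether exponentially many rounds can be needed for a fixed accuracy.

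We show that $O(\sqrt N/\varepsilon)$ rounds always suffice. This follows from a statement on protocols: every protocol can be replaced by an $r$-round protocol that has the same output distribution on every pair of inputs and reveals at most $Cn/r$ more information. Here $C$ is an absolute constant and $n$ is the size of the \emph{smaller} alphabet. The bound depends neither on the other alphabet, nor on the prior, nor on the protocol.

For this simulation problem, both exponents are optimal. The worst-case number of rounds is of exact order $1/\varepsilon$ for each fixed $n\ge6$, and of exact order $n$ for each fixed small $\varepsilon$. Our lower bounds use randomized outputs. For the computation of one fixed function, the worst-case rate is now known to lie between $r^{-2}$ and $r^{-1}$, and we do not close that gap.

The method comes from stochastic control. To bound a super-hedging price, Bouchard, Loeper and Zou \cite{BLZ}, building on \cite{BN}, shake the coefficients of a concave equation, mollify its solution with a kernel whose window depends on the point, and run a verification argument on the resulting smooth supersolution. We apply this scheme to the value function of a problem in which messages have a price. Shaking, and the idea of smoothing the approximating problem rather than its limit, are due to Krylov \cite{Kr}. The use of switching costs in error estimates is taken from \cite{BJ}. What has to be found here is a kernel compatible with the moves of both players, and a way to vary its window without destroying the supersolution property. The argument extends to several players, see Section \ref{sec:multi}.

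Let us mention some other related works. The description of information complexity by a separately concave envelope is due to \cite{MI13}, see also \cite{BGPW}, and the underlying geometry is that of the bi-martingales of \cite{AH}. Revealing slightly more than necessary in order to save rounds is already the principle of \cite{BS}. Compression theorems such as \cite{BBCR} shorten a protocol, but do not preserve its information cost up to a small additive error. Finally, \cite{GKR} and \cite{BR} together imply that the number of rounds cannot be bounded by a polynomial in the information cost alone.

\vspace{5mm}
\noindent{\bf General notations.} Logarithms are natural. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and $\|\cdot\|_1$ for the $\ell^1$ norm. We shall use Pinsker's inequality $\|p'-p\|_1^2\le2\KL(p'|p)$ and Gibbs' inequality $\E_{p'}[\phi]\le\KL(p'|p)+\log\E_p[e^{\phi}]$. \emph{Homogeneous} means positively homogeneous of degree one.

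\section{Model and simulation problem}

In this section we define protocols and their costs, rewrite them as a control problem for the posterior law of the inputs, and state the results.

\subsection{Protocols and information costs}

Alice holds an input $x\in\Xc$, Bob holds $y\in\Yc$, and outputs belong to $\Zc$. These three sets are finite, and we put $n:=|\Xc|$.

A \emph{protocol} $\pi$ is a finite rooted tree. Each internal node is owned by one player, who announces a child drawn from a law that depends on his or her own input only. This is called a \emph{move}. A public coin is a move whose law does not depend on the input. Each leaf $v$ carries an output $z(v)\in\Zc$. The \emph{transcript} $\Pi$ is the leaf that is reached, and $Q_\pi(z|x,y)$ is the probability of the output $z$ on the inputs $(x,y)$. The protocol has \emph{at most $r$ rounds} if every path from the root consists of at most $r$ blocks of consecutive moves of one player.

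If $(X,Y)$ has law $\mu$, the internal and external information costs are
$$
\IC^{\rm int}_\mu(\pi):=I(\Pi;X|Y)+I(\Pi;Y|X),\qquad \IC^{\rm ext}_\mu(\pi):=I(\Pi;X,Y).
$$
We fix either one of them and denote it by $\IC_\mu$.

\subsection{Dynamics of the posterior}

The probability of reaching a node $v$ has the product form
\begin{equation}\label{eq:rect}
P_v(x,y)=a_v(x)b_v(y),
\end{equation}
in which $a_v$ collects the moves of Alice and $b_v$ those of Bob.

Let $\Mc$ be the cone of non-negative measures on $\Xc\times\Yc$. For $\nu\in\Mc$, we denote by $|\nu|$ its mass and by $\bar\nu(x):=\sum_y\nu(x,y)$ its first marginal. For $\alpha:\Xc\to\R_+$, we set $(\alpha\nu)(x,y):=\alpha(x)\nu(x,y)$. A \emph{split of $\nu$ by Alice} is a finite family $(\alpha_j\nu)_j$ with $\alpha_j\ge0$ and $\sum_j\alpha_j\equiv1$. It is \emph{positive} if each $\alpha_j$ is everywhere positive. Splits by Bob are defined in the same way, with functions of $y$.

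Given a protocol, put $\nu_v:=P_v\nu$. The measures attached to the children of $v$ form a split of $\nu_v$ by the owner of $v$, and every split arises in this way. Let $\Phi$ be the continuous homogeneous function on $\Mc$ which, on probability measures, equals $H(X|Y)+H(Y|X)$ in the internal case and $H(X,Y)$ in the external case. Then
\begin{equation}\label{eq:IC}
\IC_\mu(\pi)=\Phi(\mu)-\sum_{v\text{ leaf}}\Phi(\mu_v).
\end{equation}

\subsection{Bellman function and round constraint}\label{sec:bellman}

The constraint on the output law will be handled by multipliers $d_z\in\R^{\Xc\times\Yc}$, $z\in\Zc$. Given these, we set
$$
G(\nu):=\Phi(\nu)+\max_{z\in\Zc}\langle d_z,\nu\rangle,\qquad J(\pi,\nu):=\sum_{v\text{ leaf}}G(\nu_v).
$$
Let $\Pc_k$ be the set of protocols in which Alice makes at most $k$ moves on every path. They have at most $2k+1$ rounds. We have to compare
$$
V(\nu):=\sup_\pi J(\pi,\nu)\quad\text{and}\quad V_k(\nu):=\sup_{\pi\in\Pc_k}J(\pi,\nu).
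$$

Call $W$ a \emph{supersolution} if $W\ge G$ and $W(\nu)\ge\sum_jW(\nu_j)$ for all splits $(\nu_j)_j$ of $\nu$, by either player. Every supersolution dominates $V$, so we look for one that is close to $V_k$.

Here is the informal reason why one should exist. If each move of Alice is charged $\lambda$, the value function is concave in her directions up to an error $\lambda$. After mollification with a noise of variance $\varepsilon$, this becomes an error $\lambda/\varepsilon$ on second derivatives, which a concave term of size $n\lambda/\varepsilon$ corrects. The noise itself reveals an amount of information of order $\varepsilon$. The best choice of $\varepsilon$ gives a loss $\sqrt{n\lambda}$, which corresponds to a loss $n/k$ with $k$ moves.

Our main result makes this precise.

\begin{theorem}\label{thm:main}
There is an absolute constant $C\le10^6$ such that, for every prior $\mu$, every protocol $\pi$ and every $r\ge2$, some protocol $\pi'$ with at most $r$ rounds satisfies
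$$
Q_{\pi'}=Q_\pi\quad\text{and}\quad \IC_\mu(\pi')\le\IC_\mu(\pi)+C\,\frac{\min(|\Xc|,|\Yc|)}{r}.
$$
\end{theorem}

A \emph{task} is a requirement on $Q_\pi$ that some protocol meets. Computing a function without error, or with a prescribed worst-case or average error, are examples. Let $\IC_\mu(\mathcal T)$ be the infimum of $\IC_\mu(\pi)$ over the protocols that perform the task $\mathcal T$, and let $\IC^r_\mu(\mathcal T)$ be the infimum over those with at most $r$ rounds. Since $\min(|\Xc|,|\Yc|)\le\sqrt N$ for $N:=|\Xc||\Yc|$, we obtain the following.

\begin{corollary}\label{cor:task}
For every task $\mathcal T$, every prior $\mu$ and every $r\ge2$,
$$
0\le\IC^r_\mu(\mathcal T)-\IC_\mu(\mathcal T)\le C\sqrt N/r.
$$
\end{corollary}

The next result, proved in Section \ref{sec:lower}, shows that both exponents in Theorem \ref{thm:main} are optimal.

\begin{theorem}\label{thm:lower}
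There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}[\rm(i)]
\item For every $r\ge1$, there are alphabets with $|\Xc|=6$, a product prior $\mu$ and a protocol $\pi$ such that $\IC_\mu(\pi')\ge\IC_\mu(\pi)+c/r$ whenever $\pi'$ has at most $r$ rounds and $Q_{\pi'}=Q_\pi$.
\item For every even $n\ge1/c$, there are alphabets with $|\Xc|=|\Yc|=n$, a product prior $\mu$ and a protocol $\pi$ such that $\IC_\mu(\pi')\ge\IC_\mu(\pi)+c$ whenever $\pi'$ has at most $cn$ rounds and $Q_{\pi'}=Q_\pi$.
\end{enumerate}
\end{theorem}

Some comments on the scope of these statements follow.

\begin{remark}[Private outputs]
In Theorem \ref{thm:main}, the output of $\pi$ may be its whole transcript. The estimate therefore also covers the models of \cite{Kaspi,MI11}, in which each player computes an output from the transcript and from his or her own input.
\end{remark}

\begin{remark}[Communication]
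By Lemma \ref{lem:compact}, the protocol $\pi'$ can be chosen so that it exchanges $O(r\log(2N|\Zc|))$ bits in the worst case. For a Boolean function, $O(\varepsilon^{-1}\sqrt N\log N)$ bits thus suffice to come within $\varepsilon\le1$ of the information complexity.
\end{remark}

\begin{remark}[Joint dependence]
Theorem \ref{thm:lower} treats the two parameters separately. For small $\varepsilon$, it gives a lower bound of order $n+1/\varepsilon$ on the worst-case number of rounds. We do not know whether the product $n/\varepsilon$ is needed when both factors are large.
\end{remark}

\section{Upper bound by smoothing}\label{sec:upper}

This section contains the proof of Theorem \ref{thm:main}. By symmetry, it is enough to obtain the bound $Cn/r$. The plan is as follows.
\begin{enumerate}
\item We charge $\lambda$ for each move of Alice and mollify the corresponding value function $V^\lambda$. With a suitable state dependent window, this produces a supersolution, and verification gives $V-V^\lambda\le70\sqrt{n\lambda}$ on probability measures. See Section \ref{sec:smooth}.
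\item This controls the expected number of moves. A restarting argument turns it into a bound that holds on every path, see Section \ref{sec:restart}.
\item The estimates do not depend on the multipliers $(d_z)_z$. We can therefore match the output law exactly by a separation argument, see Section \ref{sec:end}.
\end{enumerate}
The multipliers are fixed until Section \ref{sec:end}.

\subsection{A family of smoothed value functions}\label{sec:smooth}

\subsubsection{The problem with costly messages}

Fix $\lambda\in(0,1]$ and define
$$
K(\pi,\nu):=\sum_{v\text{ owned by Alice}}|\nu_v|,\qquad V^\lambda(\nu):=\sup_\pi\big(J(\pi,\nu)-\lambda K(\pi,\nu)\big).
$$
When $|\nu|=1$, $K(\pi,\nu)$ is the expected number of moves of Alice. The function $V^\lambda$ is homogeneous, lower semicontinuous, and bounded in absolute value by a multiple of $|\nu|$. So is
$$
\tilde V^\lambda(\nu):=\sup\Big\{\sum_jV^\lambda(\nu_j):\ (\nu_j)_j\text{ is a split of $\nu$ by Alice}\Big\}.
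$$

\begin{lemma}\label{lem:dpp}
Let $\nu\in\Mc$.
\begin{enumerate}[\rm(i)]
\item $V^\lambda(\nu)\ge G(\nu)$, and $V^\lambda(\nu)\ge\sum_jV^\lambda(\nu_j)$ for every split of $\nu$ by Bob.
\item $0\le\tilde V^\lambda(\nu)-V^\lambda(\nu)\le\lambda|\nu|$, and $\alpha\mapsto\tilde V^\lambda(\alpha\nu)$ is concave on $\R_+^\Xc$.
\item If $\xi$ is a random element of $\R_+^\Xc$ with $\E[\xi]\equiv1$, then $\E[V^\lambda(\xi\nu)]\le V^\lambda(\nu)+\lambda|\nu|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The protocol without moves gives $V^\lambda\ge G$, and the trivial split gives $\tilde V^\lambda\ge V^\lambda$. The two other inequalities in (i) and (ii) follow by performing the split and continuing with almost optimal protocols. The union of a split of $\alpha\nu$ and a split of $\alpha'\nu$ by Alice is a split of $(\alpha+\alpha')\nu$ by Alice. Thus $\alpha\mapsto\tilde V^\lambda(\alpha\nu)$ is superadditive and homogeneous, hence concave. Jensen's inequality then gives $\E[V^\lambda(\xi\nu)]\le\tilde V^\lambda(\nu)$, and (iii) follows.
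\end{proof}

\subsubsection{Shaking the posterior}

We multiply the rows of $\nu$ by independent random factors, an operation that commutes with the splits of both players. The window is described by a vector of precisions
$$
\kappa\in\Kc:=\{2^j:j\in\Z\}^\Xc.
$$
Set $q_x:=\min(1,\kappa_x)$ and $s_x:=\min(1,1/\kappa_x)$, so that $q_x/s_x=\kappa_x$. Let $B_x$ be Bernoulli with mean $q_x$ and let $N_x$ be standard Gaussian, all these variables being independent. We define
$$
\xi^\kappa(x):=\frac{B_x}{q_x}\exp\Big(\sqrt{s_x}\,N_x-\frac{s_x}{2}\Big),\qquad V^{\lambda,\kappa}(\nu):=\E[V^\lambda(\xi^\kappa\nu)].
$$
Note that $\E[\xi^\kappa]\equiv1$. The factor $B_x$ makes the error terms in (ii) and (iii) below small when $\kappa_x$ is small, which is what allows us to treat unlikely inputs.

\begin{proposition}\label{prop:shake}
Let $\nu\in\Mc$ and $\kappa\in\Kc$.
\begin{enumerate}[\rm(i)]
\item We have $G(\nu)-\sum_x\bar\nu(x)/\kappa_x\le V^{\lambda,\kappa}(\nu)\le V^\lambda(\nu)+\lambda|\nu|$. Moreover, $V^{\lambda,\kappa}(\nu)\ge\sum_jV^{\lambda,\kappa}(\nu_j)$ for every split of $\nu$ by Bob.
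\item If $\kappa'$ is obtained from $\kappa$ by halving the coordinate $x$, then
$$
V^{\lambda,\kappa'}(\nu)\le V^{\lambda,\kappa}(\nu)+\lambda\big(\kappa_x|\nu|+\bar\nu(x)\big).
$$
\item Let $h\in\R^\Xc$. On the open interval of those $t$ for which $1+th>0$ on $\Xc$, the map $t\mapsto V^{\lambda,\kappa}((1+th)\nu)$ is the sum of a concave function and of a smooth function $\varphi$ with
$$
\varphi''(0)\le5\lambda\sum_x\big(\kappa_x|\nu|+\bar\nu(x)\big)h(x)^2.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
We write $\xi$ for $\xi^\kappa$.

\textbf{a.} The upper bound in (i) and the inequality for Bob follow from Lemma \ref{lem:dpp}. For the lower bound, observe that
$$
\E[\xi(x)\log\xi(x)]=\log(1/q_x)+s_x/2\le1/\kappa_x.
$$
The function $\Phi$ is the sum of $-\sum_{x,y}\nu(x,y)\log\nu(x,y)$ and of a remainder. In the external case, the remainder is the convex function $|\nu|\log|\nu|$. In the internal case, it is the sum of the convex function $\sum_y\nu(\Xc,y)\log\nu(\Xc,y)$ and of the term $|\nu|H(Y|X)$, whose value at $\alpha\nu$ is linear in $\alpha$. Since $\max_z\langle d_z,\cdot\rangle$ is convex too, Jensen's inequality yields
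$$
\E[G(\xi\nu)]\ge G(\nu)-\sum_x\bar\nu(x)\E[\xi(x)\log\xi(x)].
$$
As $V^\lambda\ge G$, this proves (i).

\textbf{b.} The vector $\xi^{\kappa'}$ has the law of $\zeta\xi$, where $\zeta$ is independent of $\xi$, equals $1$ outside $x$, and has mean $1$ at $x$. Indeed, we take $\zeta(x)$ log-normal with logarithmic variance $1/\kappa_x$ if $\kappa_x\ge2$, and uniform on $\{0,2\}$ if $\kappa_x\le1$. On $\{B_x=0\}$ we have $\zeta\xi=\xi$. On $\{B_x=1\}$ we apply Lemma \ref{lem:dpp}(iii) conditionally on $\xi$. This gives
$$
V^{\lambda,\kappa'}(\nu)-V^{\lambda,\kappa}(\nu)\le\lambda\E\big[B_x|\xi\nu|\big]\le\lambda\big(q_x|\nu|+\bar\nu(x)\big),
$$
and (ii) follows.

\textbf{c.} Put $R:=\tilde V^\lambda-V^\lambda$. By Lemma \ref{lem:dpp}(ii), $t\mapsto\E[\tilde V^\lambda(\xi(1+th)\nu)]$ is concave. We therefore take $\varphi(t):=-\E[R(\xi(1+th)\nu)]$. Multiplying $\xi(x)$ by $1+th(x)$ has no effect if $B_x=0$. If $B_x=1$, it shifts $N_x$ by $u_x(t):=\log(1+th(x))/\sqrt{s_x}$. A Gaussian change of measure gives
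$$
\varphi(t)=-\E\big[R(\xi\nu)e^{\Theta(t)}\big],\qquad \Theta(t):=\sum_xB_x\Big(u_x(t)N_x-\frac{u_x(t)^2}2\Big).
$$
In particular $\varphi$ is smooth. We have $\Theta(0)=0$ and
$$
\Theta''(0)=-\sum_xB_xh(x)^2\Big(\frac{N_x}{\sqrt{s_x}}+\frac1{s_x}\Big).
$$
Since $0\le R(\xi\nu)\le\lambda|\xi\nu|$ and $s_x\le1$, it follows that
$$
\varphi''(0)=-\E\big[R(\xi\nu)\big(\Theta'(0)^2+\Theta''(0)\big)\big]\le\lambda\sum_x\frac{h(x)^2}{s_x}\,\E\big[|\xi\nu|B_x(1+|N_x|)\big].
$$
Now expand $|\xi\nu|=\sum_{x'}\bar\nu(x')\xi(x')$. For $x'\ne x$, independence gives $\E[\xi(x')B_x(1+|N_x|)]\le2q_x$. For $x'=x$, this expectation equals $1+\E|N_x+\sqrt{s_x}|\le3$. Hence the coefficient of $\lambda h(x)^2$ is at most
$$
2\kappa_x|\nu|+3(1+\kappa_x)\bar\nu(x)\le5\big(\kappa_x|\nu|+\bar\nu(x)\big).\qedhere
$$
\end{proof}

\subsubsection{Choice of the window and verification}

The right precision for the letter $x$ depends on its current probability, which changes along a protocol. We let a minimization choose it, because a minimum of concave functions remains concave.

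Let $\Mc_+$ be the set of those $\nu\in\Mc$ with $\bar\nu>0$ on $\Xc$. For $\nu\in\Mc_+$, define
\begin{equation}\label{eq:W}
W(\nu):=\min_{\kappa\in\Kc}\Big\{V^{\lambda,\kappa}(\nu)+\sum_x\Big(4\lambda\kappa_x|\nu|+\frac{\bar\nu(x)}{\kappa_x}\Big)\Big\}+64\sqrt\lambda\,\Psi(\nu),
\end{equation}
in which
$$
\Psi(\nu):=\sum_x\sqrt{\bar\nu(x)|\nu|}.
$$
The function $\Psi$ is concave and homogeneous, and $|\nu|\le\Psi(\nu)\le\sqrt n|\nu|$. Recall that $V^{\lambda,\kappa}(\nu)/|\nu|$ is bounded uniformly in $(\kappa,\nu)$. The sum in \eqref{eq:W} is large as soon as one $\kappa_x$ is very large or very small. So the minimum is attained, and it can be restricted to a finite subset of $\Kc$ when $\nu$ stays in a compact subset of $\Mc_+$.

\begin{proposition}\label{prop:super}
The function $W$ is homogeneous and satisfies
\begin{equation}\label{eq:sandwich}
G\le W\le V^\lambda+70\sqrt\lambda\,\Psi\quad\text{on }\Mc_+.
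\end{equation}
Moreover, $W(\nu)\ge\sum_jW(\nu_j)$ for every positive split of $\nu\in\Mc_+$, by either player.
\end{proposition}

\begin{proof}
Homogeneity is clear. We write $p_x:=\bar\nu(x)/|\nu|$.

\textbf{a.} The lower bound in \eqref{eq:sandwich} follows from Proposition \ref{prop:shake}(i). For the upper bound, choose $\kappa_x$ between $\frac12\sqrt{p_x/\lambda}$ and $\sqrt{p_x/\lambda}$. Then $4\lambda\kappa_x+p_x/\kappa_x\le5\sqrt{\lambda p_x}$. Hence $W\le V^\lambda+\lambda|\nu|+69\sqrt\lambda\Psi$, and we use $\lambda|\nu|\le\sqrt\lambda\Psi(\nu)$.

\textbf{b.} For fixed $\kappa$, the expression between braces in \eqref{eq:W} satisfies the required inequality for splits by Bob, by Proposition \ref{prop:shake}(i) and because the sum is linear in $\nu$. The inequality passes to the minimum, and it holds for $\Psi$ by concavity.

\textbf{c.} We next bound the optimal precision. Let $\kappa$ attain the minimum at $\nu$. Halving $\kappa_x$ cannot decrease the expression between braces, so Proposition \ref{prop:shake}(ii) gives
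$$
0\le\lambda(\kappa_x+p_x)-2\lambda\kappa_x+p_x/\kappa_x.
$$
Thus $\kappa_x^2\le p_x\kappa_x+p_x/\lambda$, which implies $\kappa_x\le p_x+\sqrt{p_x/\lambda}$. Since $\lambda p_x\le1$, we obtain
\begin{equation}\label{eq:kappa}
\kappa_x+p_x\le3\sqrt{p_x/\lambda}\qquad\text{for all }x\in\Xc.
\end{equation}

\textbf{d.} We turn to Alice. Let $h\ne0$ satisfy $\sum_xp_xh(x)=0$, and put $\nu_t:=(1+th)\nu$, so that $|\nu_t|=|\nu|$. Let $\kappa$ be optimal at $\nu$, and let $w(t)$ be the right-hand side of \eqref{eq:W} at $\nu_t$, computed with this fixed $\kappa$. Then $W(\nu_t)\le w(t)$, with equality at $t=0$. Moreover,
$$
\frac{d^2}{dt^2}\Psi(\nu_t)\Big|_{t=0}=-\frac{|\nu|}4\sum_x\sqrt{p_x}\,h(x)^2.
$$
By Proposition \ref{prop:shake}(iii) and \eqref{eq:kappa}, $w$ is the sum of a concave function and of a smooth function whose second derivative at $0$ is at most
$$
(15-16)\sqrt\lambda\,|\nu|\sum_x\sqrt{p_x}\,h(x)^2<0.
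$$
Hence $w$ is strictly concave near $0$. It follows that, for any affine function $\ell$, the map $t\mapsto W(\nu_t)-\ell(t)$ has no local minimum at $0$.

Consider now the convex set $\Sigma:=\{\alpha\nu:\alpha>0,\ |\alpha\nu|=|\nu|\}$ and a segment in it. On this segment, $W$ is continuous, being the minimum of finitely many functions that are continuous by Proposition \ref{prop:shake}(iii). The previous paragraph applies at each interior point of the segment. So the difference between $W$ and its chord attains its minimum at the end points, and $W$ is concave on $\Sigma$.

Finally, let $(\alpha_j\nu)_j$ be a positive split and set $m_j:=|\alpha_j\nu|/|\nu|$. Then $\nu$ is the barycenter of the points $\alpha_j\nu/m_j\in\Sigma$ with weights $m_j$. Concavity and homogeneity give $W(\nu)\ge\sum_jW(\alpha_j\nu)$.
\end{proof}

Verification now yields the central estimate.

\begin{theorem}\label{thm:verif}
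For all $\lambda\in(0,1]$ and $\nu\in\Mc$, we have $V(\nu)\le V^\lambda(\nu)+70\sqrt{n\lambda}\,|\nu|$.
\end{theorem}

\begin{proof}
After discarding the letters $x$ with $\bar\nu(x)=0$, we may assume that $\nu\in\Mc_+$. If all transition probabilities of $\pi$ are positive, we apply Proposition \ref{prop:super} at each internal node and get
$$
W(\nu)\ge\sum_{v\text{ leaf}}W(\nu_v)\ge J(\pi,\nu).
$$
Since $J(\pi,\nu)$ is continuous in the transition probabilities, $W(\nu)\ge J(\pi,\nu)$ holds for every $\pi$. Hence $V\le W$, and we conclude by \eqref{eq:sandwich}.
\end{proof}

\subsection{From costly messages to the round constraint}\label{sec:restart}

Let $\pi^1\in\Pc_1$ be the protocol in which Alice announces her input, after which Bob samples the transcript of $\pi$ and announces it. It has two rounds and $Q_{\pi^1}=Q_\pi$. Its leaves carry the measures $\mathbf 1_{\{x\}}\nu_v$, where $x\in\Xc$ and $v$ is a leaf of $\pi$. For a probability measure $\nu$, the difference $\Phi(\nu)-\sum_x\Phi(\mathbf 1_{\{x\}}\nu)$ equals $H(X|Y)$ or $H(X)$. Together with the subadditivity of $\max_z\langle d_z,\cdot\rangle$, this gives
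\begin{equation}\label{eq:trivial}
\IC_\mu(\pi^1)\le\IC_\mu(\pi)+\log n,\qquad J(\pi^1,\nu)\ge J(\pi,\nu)-|\nu|\log n.
\end{equation}

\begin{proposition}\label{prop:rounds}
Let $c_0:=280^2$. Then $V(\nu)-V_k(\nu)\le2c_0n|\nu|/k$ for all $k\ge1$ and $\nu\in\Mc$.
\end{proposition}

\begin{proof}
Set $e_k:=\sup_{|\nu|=1}(V-V_k)(\nu)$. This sequence is non-increasing, and $e_1\le\log n$ by \eqref{eq:trivial}.

\textbf{a.} We claim that
\begin{equation}\label{eq:rec}
e_{2k}\le70\sqrt{n\lambda}\,\Big(1+\frac{e_k}{\lambda k}\Big)\qquad\text{for all }k\ge1,\ \lambda\in(0,1].
\end{equation}
Fix $\nu$ with $|\nu|=1$ and $\eta>70\sqrt{n\lambda}$. By Theorem \ref{thm:verif}, some $\pi$ satisfies $J(\pi,\nu)-\lambda K(\pi,\nu)\ge V(\nu)-\eta$. Since $J(\pi,\nu)\le V(\nu)$, we have
$$
J(\pi,\nu)\ge V(\nu)-\eta\quad\text{and}\quad K(\pi,\nu)\le\eta/\lambda.
$$
By Markov's inequality, the nodes $v$ at which Alice makes her $(k+1)$-th move have total mass at most $\eta/(\lambda k)$. The subtree below such a node contributes at most $V(\nu_v)$ to $J(\pi,\nu)$. We replace it by a protocol in $\Pc_k$ that is almost optimal for $V_k(\nu_v)$. Up to an arbitrarily small error, this loses at most $e_k|\nu_v|$. The resulting protocol belongs to $\Pc_{2k}$, and \eqref{eq:rec} follows.

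\textbf{b.} Assume that $e_k\le c_0n/k$, which is true for $k=1$. If $k\ge280\sqrt n$, we take $\lambda:=c_0n/k^2$ in \eqref{eq:rec} and obtain $e_{2k}\le2\cdot70\cdot280\,n/k=c_0n/(2k)$. If $k<280\sqrt n$, then $e_{2k}\le\log n\le140\sqrt n\le c_0n/(2k)$. Thus $e_k\le c_0n/k$ whenever $k$ is a power of two, and monotonicity concludes the proof.
\end{proof}

\subsection{Exact simulation and end of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $r=2$, take $\pi'=\pi^1$. For $r\ge3$, set $k:=\lfloor(r-1)/2\rfloor\ge r/4$ and $\Delta:=2c_0n/k\le10^6n/r$.

\textbf{a.} Assume first that $\mu$ has full support, and consider
$$
\mathcal C:=\{(Q_{\pi'},t):\ \pi'\in\Pc_k,\ t\ge\IC_\mu(\pi')\}.
$$
This set is convex, because Bob can start by tossing a public coin. It is closed by Lemma \ref{lem:compact}. We have to show that it contains $(Q_\pi,\IC_\mu(\pi)+\Delta)$.

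If it does not, there are a vector $f\in\R^{\Zc\times\Xc\times\Yc}$ and a number $\theta$ such that
$$
\sup_{(Q,t)\in\mathcal C}\big(\langle f,Q\rangle-\theta t\big)<\langle f,Q_\pi\rangle-\theta\big(\IC_\mu(\pi)+\Delta\big).
$$
We have $\theta\ge0$ because $t$ can be arbitrarily large, and $\theta\ne0$ because $Q_{\pi^1}=Q_\pi$. We normalize $\theta=1$ and choose the multipliers $d_z(x,y):=f(z,x,y)/\mu(x,y)$. By \eqref{eq:IC}, every protocol $\pi'$ satisfies
$$
\langle f,Q_{\pi'}\rangle-\IC_\mu(\pi')\le J(\pi',\mu)-\Phi(\mu),
$$
with equality when the outputs at its leaves are chosen optimally. Hence $V_k(\mu)<V(\mu)-\Delta$, which contradicts Proposition \ref{prop:rounds}.

\textbf{b.} For a general $\mu$, take priors $\mu_i\to\mu$ with full support. Step a.\ provides protocols $\pi_i'$ with $Q_{\pi_i'}=Q_\pi$ and $\IC_{\mu_i}(\pi_i')\le\IC_{\mu_i}(\pi)+\Delta$. We may choose them in the compact family of Lemma \ref{lem:compact}. Any limit point has the required properties.
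\end{proof}

\section{Adding further players}\label{sec:multi}

Suppose now that players $0,1,\dots,m$ hold inputs $X_i\in\Xc_i$ and that their moves are seen by everyone. Protocols and rounds are defined as before, and the cost is the external information $I(\Pi;X_0,\dots,X_m)$. Set $\sigma:=\sum_{i=1}^m\sqrt{|\Xc_i|}$.

\begin{proposition}
For every prior $\mu$, every protocol $\pi$ and every $r\ge2m+1$, some protocol $\pi'$ with at most $r$ rounds satisfies $Q_{\pi'}=Q_\pi$ and $\IC^{\rm ext}_\mu(\pi')\le\IC^{\rm ext}_\mu(\pi)+10^6\sigma^2/r$.
\end{proposition}

\begin{proof}
Player $0$ takes the role of Bob, while $K$ and $\Pc_k$ count the moves of all the other players. Lemma \ref{lem:dpp}(ii)--(iii) holds for each $i\ge1$. We multiply $\nu$ by $\prod_{i\ge1}\xi^{\kappa^i}(x_i)$, with independent factors.

In Proposition \ref{prop:shake}(i), the error terms of the players add up. Parts (ii) and (iii) hold for each $i\ge1$: apply their proofs conditionally on the other factors, and then take expectations, using that the bounds are linear in $\nu$. In \eqref{eq:W}, we sum the penalties and the functions $\Psi$ associated with the $m$ marginals. The proofs of Proposition \ref{prop:super} and Theorem \ref{thm:verif} then give $V(\nu)\le V^\lambda(\nu)+70\sigma\sqrt\lambda|\nu|$.

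In $\pi^1$, players $1,\dots,m$ announce their inputs, so that $e_m\le\sum_{i\ge1}\log|\Xc_i|\le\sigma\le c_0\sigma^2/m$. The induction of Proposition \ref{prop:rounds}, started at $k=m$ and with $\sigma^2$ in place of $n$, gives $e_k\le2c_0\sigma^2/k$ for $k\ge m$. Lemma \ref{lem:compact} and Section \ref{sec:end} apply with only notational changes.
\end{proof}

\section{Lower bounds and examples}\label{sec:lower}

We prove Theorem \ref{thm:lower} by means of two examples. In both, the inputs are independent and $\pi$ outputs its own transcript, denoted by $Z$.

Let $\pi'$ have at most $r$ rounds and satisfy $Q_{\pi'}=Q_\pi$. After merging moves and adding trivial ones, we may assume that it consists of exactly $r$ moves, made by the two players in turn. Let $\Fc_j$ be generated by the first $j$ moves. By \eqref{eq:rect}, the inputs are independent given $\Fc_j$, and the conditional law of the input of the silent player does not change during a round. In particular, the internal and external costs coincide.

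Write $p^A\otimes p^B$ for the law of the inputs given $Z$, and $\hat p^A\otimes\hat p^B$ for their law given $\Fc_r$. Since $Z$ is $\Fc_r$-measurable, the chain rule gives
\begin{equation}\label{eq:eps}
\varepsilon:=\IC_\mu(\pi')-\IC_\mu(\pi)=\E\big[\KL(\hat p^A|p^A)\big]+\E\big[\KL(\hat p^B|p^B)\big].
\end{equation}
We shall use alphabets of the form $\{1,\dots,m\}\times\{\pm1\}$. The \emph{bias} of a law $p$ on such a set is the vector $\big(m(p(i,1)-p(i,-1))\big)_{i\le m}$. It is linear in $p$, its $\ell^1$ norm is at most $m$, and the biases of $p$ and $p'$ are at $\ell^1$ distance at most $m\|p-p'\|_1$.

\subsection{A random walk among secret targets}

In this example, Bob holds secret marks on a grid, and the posterior of Alice's input must stop on the first mark that it meets. A random walk inspects many sites, whereas one round serves only one.

\begin{proof}[Proof of Theorem \ref{thm:lower}{\rm(i)}]
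\textbf{a.} Let $\gamma>0$ be the probability that the simple random walk on $\Z^3$ never returns to its starting point, and set $\rho:=\gamma^2/16$. Choose an integer $L$ with $8r/\rho\le L^2\le32r/\rho$. Put $T:=\lfloor\gamma L^2/2\rfloor\ge\gamma L^2/4$ and $\Lambda:=L^{-1}\Z^3\cap[-1,1]^3$.

Alice's input $(i,s)$ is uniform on $\{1,2,3\}\times\{\pm1\}$. Bob's input is a family $(Y(u))_{u\in\Lambda}$ of independent Bernoulli variables with mean $L^{-2}$. In $\pi$, the players build a path in $\Lambda$ that starts from $S_0=0$. Given $S_t$, Alice announces the neighbor $S_{t+1}=u$ with probability
$$
\frac16\,\frac{1+s\,u(i)}{1+s\,S_t(i)},
$$
and Bob then announces $Y(S_{t+1})$. They stop when this value is $1$, an event that we call a \emph{hit}, or when the path reaches the boundary of the cube, or after $T$ steps.

The probabilities above telescope. Hence $S$ is a stopped simple random walk whose steps are independent of $Y$, and the bias of $p^A$ is its final position $S_*$. Under $p^B$, the coordinates of $Y$ are independent, those on the path are fixed, and the others keep their prior law.

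Let $R$ be the number of distinct sites visited at times $1,\dots,T$ by the unstopped walk. Counting last visits gives $\E[R]\ge\gamma T$. By Doob's inequality, the event $E$ that this walk stays in the open cube up to time $T$ has probability at least $1-T/L^2\ge1-\gamma/2$. Hence $\E[R\mathbf 1_E]\ge\gamma T/2$, and, since $R\le L^2$,
\begin{equation}\label{eq:hit}
\P[\text{hit}]\ge\E\big[\big(1-(1-L^{-2})^R\big)\mathbf 1_E\big]\ge\frac{\E[R\mathbf 1_E]}{2L^2}\ge\rho.
\end{equation}

\textbf{b.} We now consider $\pi'$. Let $A_j$ be the bias of the law of Alice's input given $\Fc_j$, and let $\beta_j(u):=\P[Y(u)=1|\Fc_j]$. With $\theta:=2/L^2\le1/2$ and the Euclidean norm $|\cdot|$, define
$$
g_u(a):=\frac1{4L^2}-|a-u|^2,\qquad U_j:=\sum_{u\in\Lambda}(\beta_j(u)-\theta)^+g_u(A_j).
$$
Then $U_0=0$. When Alice moves, $\beta$ is unchanged and $A$ makes a martingale step. Since each $g_u$ is concave, $\E[U_j]\le\E[U_{j-1}]$.

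When Bob moves, $A$ is unchanged and $\beta$ makes a martingale step. As $(\beta-\theta)^+=\beta-\min(\beta,\theta)$, the conditional mean of the increment of $(\beta(u)-\theta)^+$ lies in $[0,\theta]$. At most one site $u$ satisfies $g_u(A_j)>0$, so $\E[U_j]\le\E[U_{j-1}]+\theta/(4L^2)$. Therefore
\begin{equation}\label{eq:Uup}
\E[U_r]\le\frac r{2L^4}\le\frac{\rho}{16L^2}.
\end{equation}

\textbf{c.} We bound $U_r$ from below. In case of a hit, $\beta_r(S_*)=1$. Pinsker's inequality gives $|A_r-S_*|^2\le18\KL(\hat p^A|p^A)$, so the term $u=S_*$ is at least $1/(8L^2)-18\KL(\hat p^A|p^A)$.

Let $\mathcal S$ be the set of sites with $\beta_r(u)>\theta$, from which we remove $S_*$ in case of a hit. Under $p^B$, the variables $Y(u)$, $u\in\mathcal S$, are independent with mean at most $L^{-2}$. Each satisfies $\E_{p^B}[e^{Y(u)-\theta}]\le\exp((e-1)L^{-2}-\theta)\le1$. Gibbs' inequality thus yields
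$$
\sum_{u\in\mathcal S}(\beta_r(u)-\theta)\le\KL(\hat p^B|p^B).
$$
Since $g_u(A_r)\ge-(3+\sqrt3)^2\ge-23$, we deduce from \eqref{eq:eps} and \eqref{eq:hit} that $\E[U_r]\ge\rho/(8L^2)-23\varepsilon$. Comparing with \eqref{eq:Uup}, we obtain
$$
23\varepsilon\ge\frac{\rho}{16L^2}\ge\frac{\rho^2}{512\,r}.\qedhere
$$
\end{proof}

\subsection{Pointer chasing on small alphabets}

The second example is a randomized form of pointer chasing \cite{NW}, in which the nodes of a binary tree are hashed into a small set of labels.

\begin{proof}[Proof of Theorem \ref{thm:lower}{\rm(ii)}]
\textbf{a. The labels.} Let $n=2m$, and let $T$ be the largest even integer not exceeding $c_1m$, for a small absolute constant $c_1>0$. We assume $m$ large enough that $T\ge2$. Consider the complete binary tree of depth $T$, in which the children of $w$ are denoted by $w+$ and $w-$. Internal nodes of even depth belong to Alice, and the others to Bob. A \emph{subtree} is a set of internal nodes that contains the ancestors of each of its elements.

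We claim that the internal nodes can be given labels $\iota(w)\in\{1,\dots,m\}$ such that
\begin{equation}\label{eq:hash}
|H|-|\iota(H)|\le T/100\quad\text{for every subtree $H$ with }|H|\le201T.
\end{equation}
Indeed, draw the labels independently and uniformly, and suppose that $201c_1\le1$. There are at most $4^k$ subtrees with $k\le201T$ nodes, and each violates \eqref{eq:hash} with probability at most $2^k(201c_1)^{T/100}$. The union bound is less than $1$ if $c_1$ is small enough.

\textbf{b. The protocol.} Both inputs are uniform on $\{1,\dots,m\}\times\{\pm1\}$. At the node $w$, its owner, with input $(i,s)$, announces the sign $s$ if $i=\iota(w)$ and no strict ancestor of $w$ has the label $\iota(w)$. Otherwise the owner announces a fair random sign. We identify the transcript $Z$ with the set of visited nodes. The corresponding leaf is uniformly distributed.

We concatenate the biases of the two players into a vector of $\R^{2m}$, and denote by $c(w)$ the coordinate given by the owner and the label of $w$. Let $v_Z$ be the bias of $(p^A,p^B)$. If $w\in Z$ is the first node of $Z$ with its label, then $v_Z(c(w))$ is the sign announced at $w$. All the other coordinates of $v_Z$ vanish. Let $M_r$ be the bias of $(\hat p^A,\hat p^B)$. By Pinsker's inequality and \eqref{eq:eps},
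\begin{equation}\label{eq:pinsker}
\E\|M_r-v_Z\|_1\le2m\sqrt\varepsilon.
\end{equation}

\textbf{c. A balance between the players.} From now on, only the law of the transcript of $\pi'$ matters. We realize it on a Brownian filtration $(\Gc_t)_{t\le r}$, by generating the $j$-th move from the previous ones and from the Brownian increment over $[j-1,j]$. The martingales
$$
q_t(w):=\P[w\in Z|\Gc_t],\qquad\delta_t(w):=q_t(w+)-q_t(w-),\qquad M_t:=\E[M_r|\Gc_t]
$$
are then continuous, and $\delta_0=0$. On $[j-1,j]$, the coordinates of $M$ that belong to the silent player are constant.

Let $\chi(u):=((|u|-\frac12)^+)^2$. Let $F^A_t$ and $F^B_t$ be the sums of $\chi(\delta_t(w))$ over the nodes of Alice and of Bob. Then $F^A_0=F^B_0=0$ and $F^A_r+F^B_r=T/4$. Only nodes with $q_t(w)>1/2$ contribute, and they lie on a single path $w_0,\dots,w_T$ from the root. Along it,
$$
|\delta_t(w_l)|=|2q_t(w_{l+1})-q_t(w_l)|,
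$$
and $l\mapsto q_t(w_l)\in[0,1]$ is non-increasing. So $l\mapsto|\delta_t(w_l)|$ has total variation at most $3$. Since $\chi$ is $1$-Lipschitz on $[-1,1]$, pairing consecutive nodes gives $|F^A_t-F^B_t|\le3$.

In each round, the increments of $F^A$ and $F^B$ therefore differ by at most $6$. If $\Gamma$ denotes the sum over all rounds of the expected increment for the silent player, we conclude that
\begin{equation}\label{eq:Glow}
\Gamma\ge T/8-3r.
\end{equation}

\textbf{d. The contribution of one node.} For an internal node $w$, let $\tau_w:=\inf\{t\le r:q_t(w)\ge1/2\}$, with $\inf\emptyset=\infty$. Let $\Gamma_w$ be the quadratic variation accumulated by $\delta(w)$ after $\tau_w$, during the rounds in which the owner of $w$ is silent. The function $\chi$ has a Lipschitz derivative, $\chi''\le2$, and $|\delta_t(w)|<1/2$ for $t<\tau_w$. It\^o's formula thus gives $\Gamma\le\sum_w\E[\Gamma_w]$.

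Put $D_t(w):=M_t(c(w))-\delta_t(w)$. We claim that, on $\{\tau_w<\infty\}$,
\begin{equation}\label{eq:node}
\E[\Gamma_w|\Gc_{\tau_w}]\le\min\big(1,\;2\,\E\big[|D_r(w)|\,\big|\,\Gc_{\tau_w}\big]\big).
\end{equation}
The bound by $1$ holds because $|\delta(w)|\le1$. For the other one, we may assume that $|D_{\tau_w}(w)|<1$. Let $\tau'$ be the first time after $\tau_w$ at which $|D(w)|=1$. During silent rounds, $\delta(w)$ and $D(w)$ have the same quadratic variation. Conditionally on $\Gc_{\tau_w}$, the part of $\Gamma_w$ accumulated before $\tau'$ therefore has mean at most
$$
\E[D_{\tau'\wedge r}(w)^2|\Gc_{\tau_w}]\le\E\big[|D_r(w)|\,\big|\,\Gc_{\tau_w}\big].
$$
The part accumulated after $\tau'$ has conditional mean at most $\P[\tau'\le r|\Gc_{\tau_w}]$, which obeys the same bound by Doob's inequality. This proves \eqref{eq:node}.

\textbf{e. Summation over the nodes.} List the internal nodes with $\tau_w<\infty$ by increasing $\tau_w$, breaking ties by depth and then by a fixed order. Initial segments of this list are subtrees. Let $H$ consist of its first $200T$ entries, or of all of them if there are fewer. Call $w$ \emph{fresh} if $w\in H$ and no earlier entry has the same label. This event belongs to $\Gc_{\tau_w}$.

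For a stopping time $\vartheta\le r$, Doob's inequality shows that the conditional mean of the number of nodes with $\vartheta\le\tau_w<\infty$ is at most $2\sum_wq_\vartheta(w)=2T$. Taking $\vartheta=0$, we see that the list has at least $200T$ entries with probability at most $1/100$. Taking for $\vartheta$ the time of the $200T$-th entry, we deduce that the expected number of entries outside $H$ is at most $T/50$. Moreover, by \eqref{eq:hash}, at most $T/100$ nodes of $H$ are not fresh.

Fresh nodes have distinct labels, so that
$$
\sum_{w\text{ fresh}}|D_r(w)|\le\|M_r-v_Z\|_1+\sum_{w\text{ fresh}}|v_Z(c(w))-\delta_r(w)|.
$$
In the last sum, the term of a fresh node $w\in Z$ vanishes, because $w$ is the first node of $Z$ with its label. The term of a fresh node $w\notin Z$ is at most $1$, and it vanishes unless $\iota(w)$ also appears on $Z$. Applying \eqref{eq:hash} to the union of $H$ and of the internal nodes of $Z$, we see that this sum is at most $T/100$.

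We now use the second bound of \eqref{eq:node} for fresh nodes and the first one for the others. With \eqref{eq:pinsker}, this gives
$$
\Gamma\le\frac T{50}+\frac T{100}+2\Big(2m\sqrt\varepsilon+\frac T{100}\Big)=\frac T{20}+4m\sqrt\varepsilon.
$$
If $r\le T/120$, comparison with \eqref{eq:Glow} yields $\sqrt\varepsilon\ge T/(80m)$. Since $T\ge c_1m/2$, the proof is complete.
\end{proof}

\section{Appendix}

We used the following consequence of Carath\'eodory's theorem. Set
$$
D:=\max(|\Xc|,|\Yc|)+|\Xc||\Yc||\Zc|+1.
$$

\begin{lemma}\label{lem:compact}
For every prior $\mu$ and every $\pi\in\Pc_k$, there is a protocol in $\Pc_k$ with the same output law and the same cost, whose tree has depth at most $2k+1$ and at most $D$ children per node. The protocols of this form are parametrized by a compact set, on which $Q_\pi$ and $\IC_\mu(\pi)$ are continuous, jointly with $\mu$.
\end{lemma}

\begin{proof}
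We first merge consecutive moves of Bob, which bounds the depth. We then treat the nodes from the root downwards. Let $v$ be a node of Alice, the case of Bob being symmetric. If $a_v\equiv0$, we turn $v$ into a leaf. Otherwise, we attach to each child $j$ of $v$ the vector
$$
\omega_j:=\Big(a_j,\ \Big(\sum_{\ell:\,z(\ell)=z}P_\ell\Big)_{z\in\Zc},\ \sum_\ell\Phi(\mu_\ell)\Big),
$$
where $\ell$ runs over the leaves descending from $j$, possibly $j$ itself. These vectors lie in a space of dimension at most $D$. So there are $t_j\ge0$, at most $D$ of them nonzero, with $\sum_jt_j\omega_j=\sum_j\omega_j$.

We multiply the probability of moving from $v$ to $j$ by $t_j$, and delete the children with $t_j=0$. Since $\sum_jt_ja_j=a_v$, this defines a law for every $x$ with $a_v(x)>0$. For the other $x$, we choose any law on the remaining children. Each $P_\ell$ below $j$ is multiplied by $t_j$. By the homogeneity of $\Phi$ and \eqref{eq:IC}, the output law and the cost are unchanged.

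Finally, there are finitely many such trees with their owners and outputs, and the transition probabilities range over a product of simplices. Continuity follows from \eqref{eq:rect} and \eqref{eq:IC}.
\end{proof}

\end{document}
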